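\documentclass[twoside,reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathsf p}
\newcommand{\T}{\mathcal T}

\begin{document}

\title[Damped waves on typical negatively curved manifolds]{The high frequency spectrum of the damped wave equation on typical negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the two edges of the band in which the eigenvalues of the damped wave equation accumulate on a compact negatively curved manifold. The result holds in every dimension, for any given smooth damping and almost every smooth negatively curved metric in a conformal class. The edges are given by topological pressures. Unless the damping is constant, they lie strictly inside the strip of Lebeau and Sj\"ostrand. As consequences we obtain uniform $L^p$ resolvent estimates inside that strip, in the optimal region when the dimension is three, and exponential energy decay at the optimal rate for smooth data, with no geometric control condition.
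\end{abstract}

\maketitle

\section{Introduction and statement of results}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge2$, and $a\in C^\infty(M;\R)$. Given a smooth metric $g$ on $M$, the function $v=e^{it\tau}u(x)$ solves the damped wave equation
\begin{equation}\label{dwe}
\Box v:=(\p_t^2+2a\p_t-\Delta_g)v=0
\end{equation}
exactly when $u$ lies in the kernel of
\[
P(\tau)=-\Delta_g+2ia\tau-\tau^2 .
\]
The values of $\tau$ for which this kernel is non-trivial are the eigenvalues. They lie in a horizontal strip, they are symmetric under $\tau\mapsto-\overline\tau$, and $\mathcal O(\Lambda^n)$ of them, counted with multiplicity, have modulus at most $\Lambda$, see \cite{Sj}. Let $A_-$ and $A_+$ be the minimum and the maximum of $\int a\,d\mu$ over the probability measures $\mu$ on the unit tangent bundle $SM$ that are invariant under the geodesic flow. The first estimate below goes back to Lebeau and Sj\"ostrand, and the second is due to Burq, Dos Santos Ferreira and Krupchyk.

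\begin{thm}[\cite{Le}, \cite{Sj}, \cite{BDK}]\label{known}
Let $\delta>0$. If $|\Re\tau|$ is large enough and $\Im\tau\notin(A_--\delta,A_++\delta)$, then $\|P(\tau)^{-1}\|_{L^2\to L^2}\le C\langle\Re\tau\rangle^{-1}$ and, when $n\ge3$,
\begin{equation}\label{uniform}
\|u\|_{L^{\frac{2n}{n-2}}(M)}\le C\|P(\tau)u\|_{L^{\frac{2n}{n+2}}(M)},\qquad u\in C^\infty(M),
\end{equation}
with $C$ independent of $\tau$. Both estimates also hold on every entire horizontal line that is sufficiently far from the real axis.
\end{thm}

For $a=0$, the estimate \eqref{uniform} was proved in \cite{DKS}, and the optimal region for it was studied in \cite{BSSY}. For $a\ne0$ a more basic question comes first: how much of the strip $A_-\le\Im\tau\le A_+$ do the eigenvalues actually occupy?

Suppose that $g$ has negative sectional curvature. Sj\"ostrand \cite{Sj} showed that all but a density zero set of eigenvalues approach the line $\Im\tau=\overline a$, where $\overline a$ is the mean value of $a$. Anantharaman \cite{An} bounded the number of the others from above. She raised the question of their existence, and obtained a result in this direction on arithmetic surfaces. For $a\ge0$, Schenck \cite{Sc} found an eigenvalue free strip under a pressure condition, see also \cite{No}. In dimension two, Jin \cite{Ji} and Dyatlov--Jin--Nonnenmacher \cite{DJN} found such a strip for every $a\ge0$, $a\not\equiv0$. To our knowledge, the edge of the spectrum has not been located for any negatively curved metric and any non-constant damping.

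There is a natural prediction for it. For $F\in C(SM)$, let $\Pr(F)=\sup_\mu(h_\mu+\int F\,d\mu)$ be the topological pressure, where $h_\mu$ is the entropy of the invariant measure $\mu$. Let $\psi^u$ be the trace of the second fundamental form of the unstable horospheres, which is the rate of expansion of unstable volume. Set
\begin{equation}\label{beta}
\beta_-=-\tfrac12\Pr(-2a-\psi^u),\qquad \beta_+=\tfrac12\Pr(2a-\psi^u).
\end{equation}
Thus $2\beta_-$ is the decay rate of the mass of a smooth density transported by the geodesic flow with absorption rate $2a$. As we recall in Section \ref{sec_prel},
\begin{equation}\label{strict}
A_-<\beta_-<\overline a<\beta_+<A_+\quad\text{unless $a$ is constant}.
\end{equation}
The prediction is that $\beta_\pm$ are the edges. It is the counterpart for damped waves of the conjecture of Jakobson and Naud \cite{JN} on resonances of convex co-compact surfaces. See \cite{FW} for expanding maps and \cite{CABK} for the physics literature.

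We prove this prediction for almost every smooth metric. Let $(e_j)_{j\ge1}$ be a real orthonormal basis of Laplace eigenfunctions of an auxiliary smooth metric, ordered by increasing eigenvalue. Let $\alpha_j>0$ satisfy
\begin{equation}\label{alpha}
c_N\exp(-j^{1/N})\le\alpha_j\le C_Nj^{-N}\quad\text{for every }N,
\end{equation}
with $c_N>0$. An example is $\alpha_j=\exp(-\log^2j)$. Let $\mathbb P$ be the product of the uniform probability measures on $\Omega=[-1,1]^\N$. Given any smooth metric $g_0$, we obtain a family of metrics, bounded in $C^\infty$, by setting
\[
g_\xi=\exp\Big(2\sum_j\alpha_j\xi_je_j\Big)g_0,\qquad \xi\in\Omega.
\]
The following is the main theorem of the paper.

\begin{thm}\label{main}
Let $n\ge2$, and let $g_0$ and $a$ be given. For almost every $\xi$ such that $g=g_\xi$ has negative sectional curvature, the following holds for every $\delta>0$.
\begin{itemize}
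\item[(i)] Only finitely many eigenvalues lie outside the strip $\R+i(\beta_--\delta,\beta_++\delta)$. Outside this strip, and for $|\Re\tau|$ large,
\[
\|P(\tau)^{-1}\|_{L^2\to L^2}\le C|\Re\tau|^{\frac{n-3}2+\delta}.
\]
\item[(ii)] For each choice of sign and all large $\Lambda$, there are at least $\Lambda^{1-\delta}$ eigenvalues with $0\le\Re\tau\le\Lambda$ and $|\Im\tau-\beta_\pm|<\delta$.
\end{itemize}
In particular, along the eigenvalues,
\[
\liminf_{|\Re\tau|\to\infty}\Im\tau=\beta_-,\qquad \limsup_{|\Re\tau|\to\infty}\Im\tau=\beta_+ .
\]
\end{thm}

For the same metrics, the uniform estimate \eqref{uniform} extends into the strip excluded in Theorem \ref{known}.

\begin{thm}\label{main_Lp}
Let $n\ge3$ and set
\[
B_\pm=\frac{2\beta_\pm+(n-3)A_\pm}{n-1}.
\]
For almost every negatively curved $g_\xi$ and every $\delta>0$, there are $L,C>0$ such that \eqref{uniform} holds whenever $|\Re\tau|\ge L$ and $\Im\tau\notin(B_--\delta,B_++\delta)$. When $n=3$ we have $B_\pm=\beta_\pm$, and neither edge can be moved inwards.
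\end{thm}

Let $\mathcal E_v(t)=\|\p_tv(t)\|^2_{L^2}+\|\nabla v(t)\|^2_{L^2}$ be the energy of a solution of \eqref{dwe}.

\begin{cor}\label{decay}
Let $n\ge2$, $a\ge0$ and $a\not\equiv0$. For almost every negatively curved $g_\xi$, the infimum $\beta_0$ of $\Im\tau$ over the non-zero eigenvalues satisfies $0<\beta_0\le\beta_-$. For every $\beta<\beta_0$, and for no $\beta>\beta_0$, there is $C$ such that
\[
\mathcal E_v(t)\le Ce^{-2\beta t}\|(v,\p_tv)|_{t=0}\|^2_{H^{n+2}\times H^{n+1}},\qquad t\ge0,
\]
for all solutions $v$.
\end{cor}

\begin{rem}
The law of the conformal factor does not depend on $g_0$. The conclusions are therefore prevalent, in the sense of \cite{HSY}, among the negatively curved $C^\infty$ metrics of each conformal class. In particular they hold on a $C^\infty$-dense set of such metrics.
\end{rem}

\begin{rem}
The exceptional null set depends on $a$. We obtain nothing for a prescribed metric, such as one of constant curvature. We do not claim that $B_\pm$ are optimal when $n\ge4$.
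\end{rem}

Let us describe the proof. At frequency $\lambda$ and up to time $T=\kappa\log\lambda$, with $\kappa$ arbitrarily large, the propagator is a sum over geodesics. The squares of the amplitudes add up to about $e^{-2\beta_-T}$. We show that this sum exhibits square root cancellation, and that the corresponding sum for the trace often exhibits no more than that. Since $\kappa$ is arbitrary, fixed powers of $\lambda$ do not affect exponential rates in $T$, and both parts of Theorem \ref{main} follow.

The sums have a large power of $\lambda$ terms, while we use only a power of $\log\lambda$ of the random variables $\xi_j$. The phases are therefore far from independent. In place of independence we use a counting statement, Lemma \ref{partners}. It says that a bounded collection of geodesics is determined, up to a small power of $\lambda$ possibilities, by the integrals along it of the first $(\log\lambda)^C$ functions $e_j$.

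Several ingredients have a history. The lift to the universal cover is due to B\'erard \cite{Be}, and expansions valid up to any logarithmic time appear in \cite{AN}. Our moment computation is a rigorous form of Berry's diagonal approximation \cite{Ber}, and the correlated geodesics that we count include the pairs of Sieber and Richter \cite{SR}. The use of a positive definite weight to bound a trace from below is familiar from work on resonances, see \cite{JN}. Randomness was used to study traces in \cite{Go, Mo}, Weyl remainders in \cite{CG}, and eigenfunctions in \cite{IV}. A bounded frequency analogue of the Jakobson--Naud gap for random covers of large degree is proved in \cite{CMN}.

Section \ref{sec_prel} contains the geometric preliminaries and the long time parametrix. The probabilistic estimates are proved in Section \ref{sec_random}. Theorem \ref{main} and Corollary \ref{decay} are deduced in Section \ref{sec_spec}, and Theorem \ref{main_Lp} in Section \ref{sec_Lp}.

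\section{Preliminaries on negative curvature and the long time parametrix}\label{sec_prel}

In this section $g$ ranges over a set of metrics that is bounded in $C^\infty$, uniformly equivalent to $g_0$, and has sectional curvatures bounded above by a negative constant. The constants in Lemmas \ref{tempered} and \ref{parametrix} are uniform over this set. We write $\widetilde M$ for the universal cover, $\Gamma$ for the deck group, and $d$ for the distance on $\widetilde M$.

\subsection{Pressure}
For a unit speed geodesic $c$ of length $\ell_c$, set
\[
w_c=\exp\Big(-\int_c(a+\tfrac12\psi^u)\Big).
\]
Closed geodesics are oriented, need not be primitive, and are identified up to the choice of origin. The function $\psi^u$ is H\"older continuous, and the geodesic flow is a mixing Anosov flow. The standard orbit counting formulas for the pressure, see \cite[Chapters 3, 4 and 6]{PPS} and \cite[Chapter 7]{PP}, give
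\begin{equation}\label{pressure}
\begin{gathered}
\limsup_{T\to\infty}\frac1T\log\sup_{x,y\in M}\sum_{\substack{c\text{ from }y\text{ to }x\\ T\le\ell_c\le T+1}}w_c^2\le-2\beta_-,\\
\lim_{T\to\infty}\frac1T\log\sum_{\substack{c\text{ closed}\\ T\le\ell_c\le T+1}}w_c^2=-2\beta_- .
\end{gathered}
\end{equation}

The function $s\mapsto\Pr(sa-\psi^u)$ vanishes at $0$ and has slope $\overline a$ there. All its slopes lie in $[A_-,A_+]$. It is strictly convex unless $a-\overline a$ integrates to zero over every closed geodesic \cite{PP}, and in that case $a$ is constant by \cite{CS}. Since $\beta_-$ and $\beta_+$ are its mean slopes over $[-2,0]$ and $[0,2]$, we obtain \eqref{strict}.

\subsection{Polynomial bounds on the cover}
For $x,y\in\widetilde M$, let $c(s)$, $0\le s\le1$, be the geodesic from $y$ to $x$. Let $\Theta(x,y)\ge1$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$, and set
\[
\mathsf a(x,y)=\int_0^1a(c(s))\,ds,\qquad w(x,y)=(d^{n-1}\Theta)^{-1/2}e^{-d\,\mathsf a},\quad d=d(x,y).
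\]
The logarithmic radial derivative of $d^{n-1}\Theta$ is the trace of the second fundamental form of the sphere of radius $d$. By the Riccati equation, it differs from $\psi^u$ by $\mathcal O(e^{-d/C})$ for $d\ge1$. Hence $w(x,y)$ and $w_c$ are comparable when $d$ is bounded below.

Call a function $F(g;t,x,y)$, $t\ge0$, \emph{tempered} if for all $k,l\ge0$ there is an integer $C$ such that, for all $h_i\in C^\infty(M;\R)$,
\[
\big|\p_{u_1}\cdots\p_{u_k}\nabla^l_{t,x,y}F(e^{2\sum u_ih_i}g;t,x,y)\big|_{u=0}\le C(1+t+d(x,y))^C\prod_{i=1}^k\|h_i\|_{C^C}.
\]

\begin{lem}\label{tempered}
The functions $d^2$, $\mathsf a$ and $\log\Theta$ are tempered. If $F$ is tempered, then so is $\int_0^1s^\nu F(g;st,c(s),y)\,ds$ for every $\nu\ge0$.
\end{lem}

\begin{proof}
Normalize the $h_i$ in a sufficiently high $C^m$ norm. Regard $c$ as a function of $s$ and $z=(u,x,y)$, with $x$ and $y$ written in normal coordinates about given points. With $\nabla$ the connection of $g$, the geodesic equation is $\nabla_s\dot c+\Gamma_u(\dot c,\dot c)=0$, where $\Gamma_u$ is a tensor and $\Gamma_0=0$. Differentiating $k$ times in $z$, we find that $X=\nabla_{z_{i_1}}\cdots\nabla_{z_{i_{k-1}}}\p_{z_{i_k}}c$ satisfies at $u=0$ the equation
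\[
\nabla_s^2X+R(X,\dot c)\dot c=Y .
\]
Here $Y$ is a polynomial with bounded coefficients in $\dot c$, the fields $X'$ of order less than $k$, and their first two $s$-derivatives.

The sign of the curvature gives $|X|''\ge-|Y|$ wherever $X\ne0$. Therefore
\[
\sup|X|\le|X(0)|+|X(1)|+\sup|Y|,
\]
and the endpoint values are bounded. Since $|\dot c|=d$, the equation then bounds $\nabla_s^2X$, and hence $\nabla_sX$. By induction on $k$, all $z$-derivatives of $c$ and $\dot c$ are bounded by polynomials in $d$. The chain rule gives the assertions about $d^2$, $\mathsf a$ and $F$.

Finally, $f=\Delta_x(d^2/2)-n$ is tempered and vanishes on the diagonal, and
\[
\log\Theta=\int_0^1f(c(s),y)\,\frac{ds}s=\int_0^1\log(1/s)\,\p_s\big[f(c(s),y)\big]\,ds .
\]
So $\log\Theta$ is tempered as well.
\end{proof}

It follows that $d$ and $\log w$ are tempered wherever $d$ is bounded below.

\subsection{The propagator}
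Let $G(t)$ be the forward fundamental solution of \eqref{dwe}, so that $G(t)=0$ for $t<0$ and $\Box G=\delta_0(t)I$. For $\rho\in C_0^\infty((-\frac12,\frac52))$ and $T\ge1$, set
\[
K_T^\rho(\lambda)=\int\rho(t-T)e^{-i\lambda t}G(t)\,dt .
\]
This operator has a smooth kernel $K^\rho_T(\lambda;x,y)$ with respect to the volume of $g$.

\begin{lem}\label{parametrix}
There is $C_0$ such that $|K^\rho_T(\lambda;x,y)|\le C\langle\lambda\rangle^{C_0}e^{C_0T}$ for $\lambda\in\R$ and such that, for every $N$ and all $\lambda\ge1$,
\begin{equation}\label{expansion}
K^\rho_T(\lambda;x,y)=\lambda^{\frac{n-3}2}\sum_{\gamma\in\Gamma}\big(e^{-i\lambda d}wB\big)(x,\gamma y)+\mathcal O_N(\lambda^{-N}e^{C_0T}).
\end{equation}
Here $B=c_n\rho(d-T)+\sum_{k=1}^{N'}\lambda^{-k}B_k$, the constant $c_n\ne0$ depends only on $n$, and $N'$ depends on $N$. Each $B_k$ is a finite sum of functions $\rho^{(l)}(d-T)$ with tempered coefficients.
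\end{lem}

It is essential that $C_0$ does not depend on $N$.

\begin{proof}
We use Hadamard's construction on $\R\times\widetilde M$, see \cite[Section 17.4]{Ho} and \cite[Chapter 2]{BGP}. Let
\[
E_\nu=2^{-2\nu-1}\pi^{\frac{1-n}2}\chi_+^{\nu-\frac{n-1}2}(t^2-d^2),\qquad t\ge0,
\]
be the forward Riesz distributions. The transport equations read
\[
\big(\nu+t\p_t+\varrho\p_\varrho+at+\tfrac12\varrho\p_\varrho\log\Theta\big)U_\nu=-\Box U_{\nu-1},\qquad U_{-1}=0,
\]
where $\varrho=d(x,y)$ is the radial variable. They are solved by $U_0=\Theta^{-1/2}e^{-t\mathsf a}$ and $U_\nu=U_0W_\nu$, where $W_0=1$ and
\[
W_\nu(t,x,y)=-\int_0^1s^{\nu-1}\big[U_0^{-1}\Box(U_0W_{\nu-1})\big](st,c(s),y)\,ds .
\]
Then $\Box\sum_{\nu\le m}U_\nu E_\nu=\delta_{(0,y)}+(\Box U_m)E_m$. By Lemma \ref{tempered} every $W_\nu$ is tempered, and $|U_0|\le e^{t\|a\|_\infty}$.

Sum over $\Gamma$. At time $t$ at most $Ce^{Ct}$ terms are non-zero. Hence the derivatives in $(t,x)$ of order at most $m-n$ of $F=\sum_\gamma((\Box U_m)E_m)(t,x,\gamma y)$ are $\mathcal O_m(e^{Ct})$, with $C$ independent of $m$. The difference $v$ between $G$ and the parametrix is the forward solution of $\Box v=-F$. Apply the energy estimate to the time derivatives of $v$, and recover spatial derivatives from the equation. This gives $\|\p_t^kv(t)\|_{H^n}\le C_me^{C't}$ for $k\le m-2n$, with $C'$ independent of $m$. Integrating by parts in $t$, we see that $v$ contributes $\mathcal O_m(\langle\lambda\rangle^{2n-m}e^{C'T})$.

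Consider the terms $U_\nu E_\nu$. If $d<1/4$, they are smooth on the support of $\rho(t-T)$ and contribute only to the remainder. If $d\ge1/4$, write $\chi_+^\alpha(t^2-d^2)=(t+d)^\alpha\chi_+^\alpha(t-d)$ and use, for $f\in C_0^\infty$,
\[
\int f(t)\chi_+^\alpha(t-d)e^{-i\lambda t}dt\sim e^{-i\lambda d}\sum_{k\ge0}\binom{\alpha+k}{k}f^{(k)}(d)\,(i\lambda)^{-\alpha-k-1}.
\]
The remainders are controlled by finitely many derivatives of $f$, which cost only powers of $T$. Since $w=d^{-(n-1)/2}U_0|_{t=d}$, we obtain \eqref{expansion}. The first assertion follows from the same representation with $m$ fixed.
\end{proof}

From now on we fix $\rho$ with $0\le\rho\le1$ and $\rho=1$ on $[0,2]$, and write $K_T=K_T^\rho$. Let $\tau_j$ be the eigenvalues, repeated according to algebraic multiplicity, and set
\begin{equation}\label{trace_def}
\T_T(\lambda)=\sum_j\int\rho(t-T)e^{it(\tau_j-\lambda)}dt .
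\end{equation}
For $t>0$ the solution of \eqref{dwe} with data $(v_0,v_1)$ is $G'(t)v_0+G(t)(2av_0+v_1)$. The integral of the solution group against $\rho(t-T)e^{-i\lambda t}$ is a smoothing operator. Its generalized eigenspaces for non-zero eigenvalues are finite dimensional and invariant under the group, so they are spanned by generalized eigenvectors of the generator. Lidskii's theorem therefore gives
\begin{equation}\label{trace_kernel}
\T_T(\lambda)=2\int_M\big(i\lambda K_T-K_T^{\rho'}+aK_T\big)(\lambda;x,x)\,dV_g(x).
\end{equation}

\section{Random metrics. Square root cancellation}\label{sec_random}

The purpose of this section is to prove the following result. We write $\mathcal I_\Lambda=[\Lambda^{9/10},\Lambda]$.

\begin{prop}\label{as}
For almost every negatively curved $g_\xi$, all $\kappa\ge1$ and $\eps>0$, and all sufficiently large $\Lambda\in2^\N$, the following holds.
\begin{itemize}
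\item[(i)] For $\lambda\in\mathcal I_\Lambda$, $x,y\in M$ and integers $1\le T\le\kappa\log\Lambda$,
\[
|K_T(\lambda;x,y)|\le\lambda^{\frac{n-3}2}\Lambda^\eps e^{-\beta_-T}.
\]
\item[(ii)] For $T=\lfloor\kappa\log\Lambda\rfloor$, we have $|\T_T(\lambda)|\ge\Lambda^{-\eps}e^{-\beta_-T}$ on a subset of $\mathcal I_\Lambda$ of measure at least $\Lambda^{1-\eps}$, provided $\kappa$ is an integer.
\end{itemize}
\end{prop}

\subsection{Reduction to a small perturbation}
Fix $\kappa\in\N$ and a rational $0<\eps\le1/200$. For $\pp\in\mathbb Q$ and $C_1\in\N$, let $\mathcal K$ be the set of metrics $g_\xi$ with curvature at most $-1/C_1$ that satisfy, for integers $T$,
\begin{align}
\sum_{T-1\le\ell_c\le T+3}w_c^2&\le C_1e^{(\pp+\eps/\kappa)T},\qquad T\ge1,\label{K1}\\
\sum_{T\le\ell_c\le T+1}w_c^2&\ge e^{(\pp-\eps/\kappa)T},\qquad T\ge C_1.\label{K2}
\end{align}
In \eqref{K1} the sum is over the geodesics joining any two given points, or over the closed geodesics. In \eqref{K2} it is over the closed geodesics. By \eqref{pressure}, these countably many sets $\mathcal K$ cover the negatively curved $g_\xi$, and $|\pp+2\beta_-|\le\eps/\kappa$ on $\mathcal K$.

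Let $Q\ge3$ be a large constant, to be fixed in Lemma \ref{partners}, and set
\[
r=(\log\Lambda)^{-Q},\qquad J=\lceil r^{-2n}\rceil,\qquad \sigma=\Lambda^{-2/3}.
\]
Fix a probability density in $C_0^\infty((-1,1))$. Let $\omega_1,\dots,\omega_J$ be independent, each distributed according to a translate of this density by at most $1$. For $g\in\mathcal K$, set
\[
g^\omega=\exp\Big(2\sigma\sum_{j\le J}\omega_je_j\Big)g .
\]
The exponent tends to $0$ in $C^\infty$ as $\Lambda\to\infty$, so Section \ref{sec_prel} applies uniformly to these metrics.

\begin{prop}\label{local}
Let $\Lambda$ be large, uniformly in $g\in\mathcal K$ and in the translations. With probability at least $1-C\Lambda^{-\eps}$, the metric $g^\omega$ has the following properties.
\begin{itemize}
\item[(a)] $|K_T(\lambda;x,y)|^2\le\lambda^{n-3}\Lambda^{4\eps}e^{\pp T}$ for all $\lambda\in\mathcal I_\Lambda$, $x,y\in M$ and integers $1\le T\le\kappa\log\Lambda$.
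\item[(b)] For $T=\lfloor\kappa\log\Lambda\rfloor$, we have $|\T_T(\lambda)|^2\ge\Lambda^{-3\eps}e^{\pp T}$ on a subset of $\mathcal I_\Lambda$ of measure at least $\Lambda^{1-11\eps}$.
\end{itemize}
\end{prop}

\begin{proof}[Proof that Proposition \ref{local} implies Proposition \ref{as}]
Let $\mathcal B\subset\Omega$ be the Borel set of $\xi$ for which $g_\xi\in\mathcal K$ and $g_\xi$ fails (a) or (b) at the given $\Lambda$. Take $\omega$ with untranslated densities, and let $\xi^\omega$ be obtained by adding $\sigma\omega_j/\alpha_j$ to $\xi_j$ for $j\le J$. This translation changes $\mathbb P$ in total variation by at most $\sigma\sum_{j\le J}\alpha_j^{-1}$. By \eqref{alpha}, and since $J$ is bounded by a power of $\log\Lambda$, this is at most $\Lambda^{-1/2}$ for large $\Lambda$. Averaging in $\omega$, we get
\[
\mathbb P(\mathcal B)\le\Lambda^{-1/2}+\int_\Omega\operatorname{Prob}_\omega(\xi^\omega\in\mathcal B)\,d\mathbb P(\xi).
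\]
If the integrand does not vanish at $\xi$, choose $\omega^0\in[-1,1]^J$ with $\xi^{\omega^0}\in\mathcal B$. Apply Proposition \ref{local} to $g=g_{\xi^{\omega^0}}\in\mathcal K$ and the variables $\omega-\omega^0$. It follows that $\mathbb P(\mathcal B)\le C\Lambda^{-\eps}$, which is summable over $\Lambda\in2^\N$. We conclude by the Borel--Cantelli lemma, letting $\kappa,\eps,\pp,C_1$ range over their countable sets.
\end{proof}

In the rest of this section $g\in\mathcal K$ is fixed. Geodesics, distances and weights refer to $g$ unless they carry the superscript $\omega$. We write $X\lessapprox Y$ if $X\le C(\log\Lambda)^CY$ with $C$ independent of $\Lambda$, $g$, $\omega$, $\lambda$, $T$ and of the points and geodesics involved. In particular $\|e_j\|_{C^m}\lessapprox1$ for $j\le J$ and each $m$.

A quantity is \emph{negligible} if it is $\mathcal O(\Lambda^{-N})$, where $N$ can be prescribed in advance by taking enough terms in our expansions. The weights, their inverses, and the number of geodesics of length at most $T_*:=\kappa\log\Lambda+3$ are all bounded by a fixed power of $\Lambda$. Hence negligible errors remain so after summation over tuples of geodesics of a fixed size.

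\subsection{Counting correlated geodesics}
We consider one of two families: the geodesics from $y$ to $x$ with $1/4\le\ell_c\le T_*$, for given $x,y\in M$, or the closed geodesics with $\ell_c\le T_*$. To each geodesic we attach the vector
\[
I_c=\Big(\int_ce_j\Big)_{j\le J}\in\R^J .
\]
Two $k$-tuples $\mathbf c$, $\mathbf c'$ from the family are \emph{partners}, written $\mathbf c\sim\mathbf c'$, if each of the subsets $\bigcup c_i$ and $\bigcup c_i'$ of $M$ lies within distance $r$ of the other. This relation is reflexive and symmetric.

\begin{lem}\label{partners}
If $Q$ is large enough, depending on $\mathcal K$, $\kappa$ and $\eps$, then the following holds for each fixed $k$ and all large $\Lambda$.
\begin{itemize}
\item[(i)] If $\mathbf c\not\sim\mathbf c'$ and $\lambda_i,\lambda_i'\in[\mu,2\mu]$, $\mu>0$, then
\[
\Big|\sum_i\lambda_iI_{c_i}-\sum_i\lambda_i'I_{c_i'}\Big|_\infty\gtrapprox\mu .
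\]
\item[(ii)] Every $k$-tuple has at most $\Lambda^{k\eps}$ partners.
\end{itemize}
\end{lem}

\begin{proof}
(i) By symmetry, assume that some $z\in c_1'$ is at distance greater than $r$ from $\bigcup c_i$. Choose $0\le f\le1$ supported in $B(z,r)$, equal to $1$ on $B(z,r/2)$, and with $\|f\|_{C^m}\le C_mr^{-m}$. Its coefficients $f_j$ in the basis $(e_j)$ are bounded. Sobolev embedding and Weyl's law give
\[
\Big\|f-\sum_{j\le J}f_je_j\Big\|_{L^\infty}\le CJ^{-\frac{n+2}n}\|f\|_{H^{2n+2}}\le Cr^2 .
\]
If $\eta$ denotes the vector in (i), then
\[
\frac{\mu r}2\le\sum_i\lambda_i'\int_{c_i'}f-\sum_i\lambda_i\int_{c_i}f\le CJ|\eta|_\infty+Ck\mu T_*r^2 .
\]
Since $T_*r\to0$, we get $|\eta|_\infty\ge\mu r/(CJ)$.

(ii) It suffices to show that at most $\Lambda^\eps$ geodesics $c$ of the family lie within distance $r$ of $\bigcup c_i$. Fix $\delta_0>0$ much smaller than $1/4$ and than the injectivity radius. Prolong each $c_i$ by length $1$ at both ends, and let $\Sigma\subset SM$ be the set of unit tangent vectors to these geodesics, with both orientations.

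We claim that every $\dot c(s)$ is within $r^{1/2}$ of $\Sigma$. Cover $\bigcup c_i$ by $m\le CkT_*$ geodesic segments of length $\delta_0$, and take a subarc of $c$ of length $\delta_0$ containing $c(s)$. This subarc spends a time at least $\delta_0/m$ within distance $r$ of one of the segments. So it contains two points, at least $\delta_0/m$ apart, that are both $r$-close to that segment. At the first of them, $\dot c$ is within $Cmr$ of a unit tangent vector to the segment. Flowing for a time at most $\delta_0$, we find that $\dot c(s)$ is within $CkT_*r\le r^{1/2}$ of $\Sigma$, as claimed.

The geodesic flow expands distances at most exponentially. Hence there is $L=C^{-1}\log(1/r)$ such that two orbits starting $r^{1/2}$ apart stay $\delta_0$ apart for time $L$. Mark points at spacing $\delta_0$ along the orbit segments that make up $\Sigma$. There are at most $CkT_*$ of them. For each integer $0\le l\le\ell_c/L$, choose a point of $\Sigma$ within $r^{1/2}$ of $\dot c(lL)$, and record a marked point $\nu_l$ lying within time $\delta_0$ of it on the same orbit. For $0\le s\le L$, the point $c(lL+s)$ is then within $2\delta_0$ of the point at time $s$ on the geodesic issued from $\nu_l$. Record also $\lfloor\ell_c/\delta_0\rfloor$. For a closed geodesic we make this record from any one origin.

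Two geodesics with the same record stay $C\delta_0$-close after a linear change of parameter. They are therefore homotopic, with fixed endpoints or freely. In negative curvature this forces them to coincide. The number of records is at most
\[
(CkT_*)^{T_*/L+2}\le\Lambda^{C'\kappa/Q}
\]
for large $\Lambda$, with $C'$ independent of $k$ and $Q$, because $L=C^{-1}Q\log\log\Lambda$. We take $Q\ge C'\kappa/\eps$.
\end{proof}

Say that a function $b(\omega)$ is \emph{slow of size $S$} if $|\p_{\omega_j}^lb|\lessapprox S$ for each $l\ge0$, uniformly in $j\le J$. Products of slow functions are slow, and their sizes multiply. If $b$ is slow of size $S$ and $\eta\in\R^J$, then repeated integration by parts in a variable $\omega_j$ with $|\eta_j|=|\eta|_\infty$ gives
\begin{equation}\label{ibp}
|\eta|_\infty\ge\Lambda^{3/4}\quad\Longrightarrow\quad \E\big[b\,e^{-i\sigma\omega\cdot\eta}\big]=\mathcal O_N(\Lambda^{-N}S)\quad\text{for all }N.
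\end{equation}
Indeed, each step gains the factor $(\sigma|\eta_j|)^{-1}\le\Lambda^{-1/12}$.

\begin{lem}\label{moments}
Let $\lambda\in\mathcal I_\Lambda$ and $1\le T\le\kappa\log\Lambda$. Let $X=\sum_cb_c(\omega)e^{-i\lambda\sigma\omega\cdot I_c}$, where $c$ runs over the geodesics of one family with $T-1\le\ell_c\le T+3$, and $b_c$ is slow of size $w_c$. Then, for each $k$,
\[
\E|X|^{2k}\lessapprox(\Lambda^{2\eps}e^{\pp T})^k .
\]
\end{lem}

\begin{proof}
Expand $X^k\overline X{}^k$ as a sum over pairs $\mathbf c,\mathbf c'$ of $k$-tuples, and write $w_{\mathbf c}=\prod w_{c_i}$. By Lemma \ref{partners}(i) and \eqref{ibp}, the pairs with $\mathbf c\not\sim\mathbf c'$ have a negligible total expectation. For the others, Lemma \ref{partners}(ii) gives
\begin{equation}\label{schur}
\sum_{\mathbf c\sim\mathbf c'}w_{\mathbf c}w_{\mathbf c'}\le\sum_{\mathbf c\sim\mathbf c'}\frac{w_{\mathbf c}^2+w_{\mathbf c'}^2}2\le\Lambda^{k\eps}\Big(\sum_cw_c^2\Big)^k\le C(\Lambda^{2\eps}e^{\pp T})^k,
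\end{equation}
where we used \eqref{K1} in the last step.
\end{proof}

\subsection{Upper bound for the kernel}
We prove Proposition \ref{local}(a). Let $c$ be the projection to $M$ of the geodesic from $\gamma y$ to $x$, and suppose that its length is bounded below and at most $T_*$. The first variation formula and Lemma \ref{tempered} give
\begin{equation}\label{taylor}
d^\omega(x,\gamma y)=\ell_c+\sigma\omega\cdot I_c+q_c(\omega),\qquad q_c\text{ slow of size }\sigma^2.
\end{equation}
As $\lambda\sigma^2\le\Lambda^{-1/3}$, the function $e^{-i\lambda q_c}$ is slow of size $1$. Lemma \ref{tempered} also shows that $w^\omega B^\omega$ is slow of size $w_c$. Thus the sum over $\Gamma$ in \eqref{expansion}, for the metric $g^\omega$, is of the form $X$ in Lemma \ref{moments}. For fixed $\lambda,x,y,T$, Markov's inequality gives
\[
\operatorname{Prob}\big(|X|^2>\Lambda^{3\eps}e^{\pp T}\big)\lessapprox\Lambda^{-k\eps}\quad\text{for each }k.
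\]
For every $\omega$, the first derivatives of this explicit sum in $(\lambda,x,y)$ are bounded by a fixed power of $\Lambda$. It is therefore enough to control it on a net of cardinality $\Lambda^C$, with $C$ independent of $k$. We take $k$ large and sum the probabilities over the net and over $T$. The remainder in \eqref{expansion} is negligible, so (a) follows.

\subsection{Lower bound for the trace}
From now on $T=\lfloor\kappa\log\Lambda\rfloor$, and $c$ runs over the closed geodesics of $g$ with $T-1\le\ell_c\le T+3$. Set $\ell_c(\omega)=\ell_c+\sigma\omega\cdot I_c$.

\begin{lem}\label{trace}
For the metric $g^\omega$ and $\lambda\in\mathcal I_\Lambda$, we have, up to a negligible error,
\[
\T_T(\lambda)=c_n'X(\lambda),\qquad X(\lambda)=\sum_cb_c(\omega,\lambda)e^{-i\lambda\ell_c(\omega)},
\]
where $c_n'\ne0$ and $b_c$ is slow of size $w_c$. Moreover $b_c=V_c+\mathcal O(\Lambda^{-1/5}w_c)$, where $V_c$ is independent of $\omega$ and $\lambda$, $0\le V_c\lessapprox w_c$, and $V_c\gtrapprox w_c$ if $T\le\ell_c\le T+1$.
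\end{lem}

\begin{proof}
Choose $0\le\vartheta\in C_0^\infty(\widetilde M)$ whose translates under $\Gamma$ sum to $1$. By \eqref{trace_kernel} and \eqref{expansion}, $\T_T(\lambda)$ is, up to a negligible error, the sum over $\gamma\ne1$ of the integrals
\begin{equation}\label{orbital}
\lambda^{\frac{n-1}2}\int\vartheta(x)\big(e^{-i\lambda d^\omega}w^\omega\widetilde B^\omega\big)(x,\gamma x)\,dV_{g^\omega}(x).
\end{equation}
Here $\widetilde B$ has the same form as $B$, with leading term $2ic_n\rho(d-T)$.

We apply stationary phase with the unperturbed phase $\phi(x)=d(x,\gamma x)$. This function is convex. It attains its minimum $\ell_c$ on the axis of $\gamma$, which projects onto a closed geodesic $c$. Let $H$ be its Hessian on the normal space to the axis. By the second variation formula,
\[
H(z,z)=\int_0^{\ell_c}\big(|Z'|^2-\langle R(Z,\dot c)\dot c,Z\rangle\big)\,ds\ge C^{-1}|z|^2,
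\]
where $Z$ is the Jacobi field with boundary values $z$ and $\gamma_*z$. All derivatives of $\phi$ are $\lessapprox1$ in the relevant region, by Lemma \ref{tempered}. Hence the Morse lemma in the normal variables applies in a tube of radius $(\log\Lambda)^{-C}$ about the axis, with a change of variables whose derivatives are $\lessapprox1$. By convexity, $|\nabla\phi|\gtrapprox1$ outside half of this tube.

Put $e^{-i\Psi}$ into the amplitude, where
\[
\Psi(x,\omega)=\lambda\big(d^\omega(x,\gamma x)-\phi(x)-\sigma\omega\cdot I_c\big).
\]
By Lemma \ref{tempered}, each $x$-derivative of $\Psi$ is slow of size $\lambda\sigma\le\Lambda^{1/3}$. On the axis, $\Psi$ itself is slow of size $\Lambda^{-1/3}$, by \eqref{taylor}. Away from the axis, each integration by parts gains $\Lambda^{1/3}/\lambda$ up to logarithms, so that region is negligible.

Near the axis, the $l$-th term of the stationary phase expansion involves $\lambda^{-l}$ and at most $2l$ derivatives of the amplitude, evaluated on the axis. After removal of the factor $e^{-i\lambda\ell_c(\omega)}$, it is therefore slow of size
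\[
(\Lambda^{2/3}/\lambda)^lw_c\le\Lambda^{-7l/30}w_c .
\]
The remainder after sufficiently many terms is negligible. The powers of $\lambda$ in the leading term cancel, and the signature factor is the same for all $\gamma$ because $H>0$.

We now sum over the $\gamma$ in one conjugacy class. There are $\lessapprox1$ contributing terms, and the cutoffs $\vartheta$ add up to an integration over the primitive closed geodesic $c^\sharp$ underlying $c$. We obtain the stated expansion, with
\[
V_c=\rho(\ell_c-T)\int_{c^\sharp}w(x,\gamma x)(\det H)^{-1/2}\,ds .
\]
The bounds on $V_c$ follow from $C^{-1}\le\det H\lessapprox1$, from the comparability of $w(x,\gamma x)$ and $w_c$ on the axis, and from $C^{-1}\le\ell_{c^\sharp}\le T_*$.
\end{proof}

We can now prove Proposition \ref{local}(b). Write $|X(\lambda)|^2=D(\lambda)+Y(\lambda)$, where $D$ is the sum over the pairs $c\sim c'$ and $Y$ is the sum over the pairs $c\not\sim c'$. We integrate against the weight $\Phi(\lambda)=1-\lambda/\Lambda$.

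\emph{The partner terms.} Set
\[
D_0(\lambda)=\sum_{c\sim c'}V_cV_{c'}\cos\big(\lambda(\ell_c(\omega)-\ell_{c'}(\omega))\big),\qquad0\le\lambda\le\Lambda .
\]
By \eqref{schur} with $k=1$ and Lemma \ref{trace},
\[
|D_0|\lessapprox\Lambda^{2\eps}e^{\pp T}\ \text{ on }[0,\Lambda],\qquad |D-D_0|\lessapprox\Lambda^{2\eps-1/5}e^{\pp T}\ \text{ on }\mathcal I_\Lambda .
\]
The integral $\int_0^\Lambda\Phi(\lambda)\cos(\lambda u)\,d\lambda$ is non-negative for every real $u$, and equals $\Lambda/2$ at $u=0$. Keeping only the terms $c=c'$ and using \eqref{K2}, we get
\[
\int_0^\Lambda\Phi D_0\,d\lambda\ge\frac\Lambda2\sum_cV_c^2\gtrapprox\Lambda^{1-\eps}e^{\pp T}.
\]
The interval $[0,\Lambda^{9/10}]$ contributes $\lessapprox\Lambda^{9/10+2\eps}e^{\pp T}$, which is much smaller. Hence, for every $\omega$,
\begin{equation}\label{D}
\int_{\mathcal I_\Lambda}\Phi D\,d\lambda\gtrapprox\Lambda^{1-\eps}e^{\pp T}.
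\end{equation}

\emph{The remaining terms.} Split $\mathcal I_\Lambda$ into $\mathcal O(\log\Lambda)$ intervals $\mathcal I\subset[\mu,2\mu]$. The quantity $\E|\int_{\mathcal I}\Phi Y\,d\lambda|^2$ is an integral over $(\lambda,\lambda')\in\mathcal I^2$ of a sum over $c_1\not\sim c_2$ and $c_3\not\sim c_4$. Each term has the form $\E[b\,e^{-i\sigma\omega\cdot\eta}]$, with $b$ slow of size $\prod w_{c_i}$ and
\[
\eta=\lambda(I_{c_1}-I_{c_2})-\lambda'(I_{c_3}-I_{c_4}).
\]
By \eqref{ibp}, only the terms with $|\eta|_\infty<\Lambda^{3/4}$ matter. This condition has two consequences, both by Lemma \ref{partners}(i).
\begin{itemize}
\item It forces $(c_1,c_4)\sim(c_2,c_3)$.
\item Since $|I_{c_1}-I_{c_2}|_\infty\gtrapprox1$, it confines $\lambda$ to an interval of length $\lessapprox\Lambda^{3/4}$ once $\lambda'$ and the four geodesics are given.
\end{itemize}
Using \eqref{schur} with $k=2$ and then summing over the intervals, we obtain
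\[
\E\Big|\int_{\mathcal I_\Lambda}\Phi Y\,d\lambda\Big|^2\lessapprox\Lambda^{7/4+4\eps}e^{2\pp T}.
\]
By Chebyshev's inequality, $|\int_{\mathcal I_\Lambda}\Phi Y\,d\lambda|\le\Lambda^{9/10}e^{\pp T}$ outside an event of probability $\lessapprox\Lambda^{4\eps-1/20}$. This probability is less than $\Lambda^{-\eps}$ for large $\Lambda$.

Combine this with \eqref{D}, and apply Lemma \ref{moments} with $k=2$ together with Markov's inequality. With probability at least $1-C\Lambda^{-\eps}$,
\[
\int_{\mathcal I_\Lambda}|\T_T|^2d\lambda\ge\Lambda^{1-2\eps}e^{\pp T},\qquad\int_{\mathcal I_\Lambda}|\T_T|^4d\lambda\le\Lambda^{1+6\eps}e^{2\pp T}.
\]
The set where $|\T_T|^2\ge\Lambda^{-3\eps}e^{\pp T}$ then carries at least half of the first lower bound. By the Cauchy--Schwarz inequality its measure is at least $\frac14\Lambda^{1-10\eps}$. This proves Proposition \ref{local}, and with it Proposition \ref{as}. \qed

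\section{Location of the spectrum. Proof of Theorem \ref{main} and Corollary \ref{decay}}\label{sec_spec}

Fix a metric for which Proposition \ref{as} holds for both $a$ and $-a$. The rest of the paper is deterministic. Replacing $(a,\tau)$ by $(-a,-\tau)$ leaves $P(\tau)$ unchanged and exchanges the two edges, so we only treat $\beta_-$. By the symmetry $\tau\mapsto-\overline\tau$ we may take $\lambda=\Re\tau>0$. We write $R(\tau)=P(\tau)^{-1}$.

\subsection{The eigenvalue free region}
Let $\chi$ be smooth, equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. For integers $T\ge0$, set $\chi_T(t)=\chi(t-T)$ and
\[
R_T(\tau)=\int\chi_T(t)e^{-i\tau t}G(t)\,dt .
\]
Taking the Fourier transform of $\Box(\chi_TG)$, we find
\begin{equation}\label{cutoff}
P(\tau)R_T=I+S_T,\qquad S_T=\int\big(2(a+i\tau)\chi_T'-\chi_T''\big)e^{-i\tau t}G(t)\,dt .
\end{equation}

Let $\widetilde\chi\in C_0^\infty(\R)$ agree with $\chi$ for $t\ge-1$. Since $R(\zeta)$ is the Fourier transform of $G$ for $\Im\zeta$ very negative, we have, for $C_2$ large,
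\[
R_0(\tau)=\frac1{2\pi}\int_{\Im\zeta=-C_2}\widehat{\widetilde\chi}(\tau-\zeta)R(\zeta)\,d\zeta .
\]
By Theorem \ref{known}, on every horizontal strip,
\begin{equation}\label{R0}
\|R_0(\tau)\|_{L^2\to L^2}\le C\langle\tau\rangle^{-1},\qquad\|R_0(\tau)\|_{L^{\frac{2n}{n+2}}\to L^{\frac{2n}{n-2}}}\le C\quad(n\ge3).
\end{equation}

\begin{prop}\label{kernel}
Let $\delta,\eps,C_3>0$. If $-C_3\le\Im\tau\le\beta_--\delta$ and $\lambda=\Re\tau$ is large, then $P(\tau)$ is invertible and
\[
\|R(\tau)-R_0(\tau)\|_{L^1\to L^\infty}\le C\lambda^{\frac{n-3}2+\eps}.
\]
\end{prop}

\begin{proof}
We may assume that $\eps<1/2$. Take an integer $\kappa\ge5n/\delta$, set $T=\lfloor\kappa\log\lambda\rfloor$, and choose $\Lambda\in2^\N\cap[2\lambda,4\lambda]$.

Let $f$ be smooth and supported in $[0,2]$, and let $1\le m\le T$ be an integer. Write $f(t)e^{t\Im\tau}$ as $\rho(t)$ times its Fourier integral. This expresses $\int f(t-m)e^{-i\tau t}G(t)\,dt$ as $e^{m\Im\tau}$ times an integral of $K_m(\lambda-\mu)$ against a rapidly decreasing function of $\mu$. For $|\mu|\le\lambda/2$ we use Proposition \ref{as}(i). The range $|\mu|>\lambda/2$ contributes $\mathcal O(\lambda^{-\infty})$, by the first bound in Lemma \ref{parametrix}. Hence
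\[
\Big\|\int f(t-m)e^{-i\tau t}G(t)\,dt\Big\|_{L^1\to L^\infty}\le C_f\lambda^{\frac{n-3}2+\eps}e^{-\delta m}.
\]
Apply this to $\chi_m-\chi_{m-1}$ and sum over $1\le m\le T$. Apply it also to $\chi_T'$ and $\chi_T''$. We get
\begin{equation}\label{RT}
\|R_T-R_0\|_{L^1\to L^\infty}\le C\lambda^{\frac{n-3}2+\eps},\qquad\|S_T\|_{L^1\to L^\infty}\le C\lambda^{-4n}.
\end{equation}

Thus $I+S_T$ is invertible on $L^2$, and \eqref{cutoff} shows that $P(\tau):H^2\to L^2$ is onto. It is Fredholm of index zero, so it is invertible. From $R=R_T(I+S_T)^{-1}$, \eqref{R0} and \eqref{RT}, we obtain
\begin{equation}\label{L2}
\|R(\tau)\|_{L^2\to L^2}\le C\lambda^{\frac{n-3}2+\eps}.
\end{equation}

The operator $(1-\Delta_g)^{-1}$ maps $L^p$ to $L^q$ when $0\le1/p-1/q\le1/n$. Iterating this at most $n$ times gives
\begin{equation}\label{elliptic}
\|u\|_{L^\infty}\le C\langle\tau\rangle^{2n}\big(\|P(\tau)u\|_{L^\infty}+\|u\|_{L^2}\big).
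\end{equation}
So $\|R(\tau)\|_{L^\infty\to L^\infty}\le C\lambda^{3n}$. The proposition now follows from \eqref{RT} and the identity $R-R_0=(R_T-R_0)-RS_T$.
\end{proof}

Theorem \ref{main}(i) follows from Proposition \ref{kernel}, \eqref{L2} and Theorem \ref{known}.

\subsection{Eigenvalues near the edge}
Let $0<\delta<1$. Take an integer $\kappa\ge(n+2)/\delta$, and set $\eps=\delta/3$ and $T=\lfloor\kappa\log\Lambda\rfloor$. For every $N$, the $j$-th term of \eqref{trace_def} is at most
\[
C_Ne^{-T\Im\tau_j}\langle\Re\tau_j-\lambda\rangle^{-N}.
\]
Suppose that $\lambda\in\mathcal I_\Lambda$, and that no eigenvalue satisfies both $|\Re\tau_j-\lambda|\le\Lambda^\eps$ and $\Im\tau_j<\beta_-+\delta$. The polynomial bound on the number of eigenvalues then gives
\[
|\T_T(\lambda)|\le C\Lambda^ne^{-(\beta_-+\delta)T}+\mathcal O(\Lambda^{-\infty})\le C\Lambda^{-2}e^{-\beta_-T}.
\]
This is incompatible with the lower bound in Proposition \ref{as}(ii).

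Hence, for large $\Lambda\in2^\N$, a subset of $\mathcal I_\Lambda$ of measure at least $\Lambda^{1-\eps}$ lies within $\Lambda^\eps$ of the real parts of eigenvalues with $\Im\tau_j<\beta_-+\delta$. There must be at least $\frac12\Lambda^{1-2\eps}$ such eigenvalues with $\frac12\Lambda^{9/10}\le\Re\tau_j\le2\Lambda$. By part (i), they satisfy $\Im\tau_j>\beta_--\delta$ when $\Lambda$ is large. Since $2\eps<\delta$, this proves Theorem \ref{main}(ii). \qed

\subsection{Decay of the energy}
Let $a\ge0$ and $a\not\equiv0$. Then $\beta_->0$. This follows from \eqref{strict} if $a$ is not constant, and from $\beta_-=a$ if it is. Pairing $P(\tau)u=0$ with $u$ and using unique continuation shows that every non-zero eigenvalue has $\Im\tau>0$. By Theorem \ref{main}, $0<\beta_0\le\beta_-$. The solutions $e^{it\tau}u$ rule out every $\beta>\beta_0$.

Let $0<\beta<\beta_0$, and let $\theta(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. The function $F=\Box(\theta v)$ is supported in $0\le t\le1$. On horizontal strips, its Fourier transform in time satisfies
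\[
\|\widehat F(\tau)\|_{L^2}\le C\langle\tau\rangle^{-n-1}\|(v,\p_tv)|_{t=0}\|_{H^{n+2}\times H^{n+1}}.
\]
For $t\ge1$,
\[
v(t)=\frac1{2\pi}\int_{\Im\tau=-1}e^{it\tau}R(\tau)\widehat F(\tau)\,d\tau .
\]
For $-1\le\Im\tau\le\beta$ and $|\tau|$ large, \eqref{L2} and the equation give
\[
|\tau|\,\|R(\tau)\|_{L^2\to L^2}+\|R(\tau)\|_{L^2\to H^1}\le C|\tau|^{\frac{n-1}2+\eps}.
\]
As $\frac{n-1}2+\eps-n-1<-1$, we may move the contour to $\Im\tau=\beta$ in the formulas for $\p_tv$ and $\nabla v$. The only pole crossed is $\tau=0$. It is simple because $\int a\,dV_g>0$, and its residue is a constant function, which has no energy. This proves Corollary \ref{decay}. \qed

\section{Uniform resolvent estimates. Proof of Theorem \ref{main_Lp}}\label{sec_Lp}

We keep the metric and the notation of Section \ref{sec_spec}, and again treat only the lower edge. If $a$ is constant, then $B_\pm=A_\pm$ and \eqref{uniform} is contained in Theorem \ref{known}. So assume that $A_-<\beta_-$. By Theorem \ref{known}, it suffices to consider $\tau_0$ with $|\Re\tau_0|$ large and
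\[
A_--\delta\le\Im\tau_0\le B_--\delta .
\]
By \eqref{R0}, we only need to estimate $R(\tau_0)-R_0(\tau_0)$.

Choose $\frac2n\le\theta<\frac2{n-1}$ so close to $\frac2{n-1}$ that $(1-\theta)A_-+\theta\beta_-\ge B_--\delta/2$. Then
\[
\Im\tau_0=(1-\theta)(A_--s)+\theta(\beta_--s),
\]
where $s$ lies in a fixed compact subinterval of $[\delta/2,\infty)$.

By Theorem \ref{main}(i), $R(\tau)$ has finitely many poles in the half-plane $\Im\tau\le\beta_--\delta/2$. Let $m(\tau)$ be a rational function that vanishes at these poles to the order of each, has no poles in this half-plane, and tends to $1$ at infinity. Then
\[
Z(\tau)=m(\tau)\big(R(\tau)-R_0(\tau)\big)
\]
is holomorphic on the strip $A_--s\le\Im\tau\le\beta_--s$, and its $L^2$ operator norm grows at most polynomially there. Theorem \ref{known}, \eqref{R0} and Proposition \ref{kernel} give
\begin{align*}
\|Z(\tau)\|_{L^2\to L^2}&\le C\langle\tau\rangle^{-1},&&\Im\tau=A_--s,\\
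\|Z(\tau)\|_{L^1\to L^\infty}&\le C\langle\tau\rangle^{\frac{n-3}2+\eps},&&\Im\tau=\beta_--s,
\end{align*}
uniformly in $s$. For bounded $\tau$, the second bound follows from $Z=-mRS_0$, the smoothness of the kernel of $S_0$, and \eqref{elliptic}.

Apply Stein's interpolation theorem to the family $e^{-(\tau-\tau_0)^2}Z(\tau)$. With $1/q=(1-\theta)/2$, we obtain
\[
\|Z(\tau_0)\|_{L^{q'}\to L^q}\le C|\tau_0|^{-1+\theta\frac{n-1}2+\theta\eps}\le C,
\]
provided $\eps$ is small enough, since $\theta<\frac2{n-1}$. The condition $\theta\ge\frac2n$ means that $q\ge\frac{2n}{n-2}$. As $M$ is compact and $m(\tau_0)$ is close to $1$, H\"older's inequality gives the required bound on $R(\tau_0)-R_0(\tau_0)$. This proves \eqref{uniform}.

When $n=3$, Theorem \ref{main}(ii) provides eigenvalues with arbitrarily large real part and with imaginary part arbitrarily close to $B_\pm=\beta_\pm$. At each of them \eqref{uniform} fails. Hence the region is optimal, and Theorem \ref{main_Lp} is proved. \qed

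\begin{thebibliography}{99}

\bibitem{An} N. Anantharaman, \emph{Spectral deviations for the damped wave equation}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{AN} N. Anantharaman, S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier \textbf{57} (2007).

\bibitem{BGP} C. B\"ar, N. Ginoux, F. Pf\"affle, \emph{Wave equations on Lorentzian manifolds and quantization}, European Mathematical Society, 2007.

\bibitem{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977).

\bibitem{Ber} M. V. Berry, \emph{Semiclassical theory of spectral rigidity}, Proc. Roy. Soc. London Ser. A \textbf{400} (1985).

\bibitem{BSSY} J. Bourgain, P. Shao, C. Sogge, X. Yao, \emph{On $L^p$-resolvent estimates and the density of eigenvalues for compact Riemannian manifolds}, Comm. Math. Phys. \textbf{333} (2015).

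\bibitem{BDK} N. Burq, D. Dos Santos Ferreira, K. Krupchyk, \emph{From semiclassical Strichartz estimates to uniform $L^p$ resolvent estimates on compact manifolds}, Int. Math. Res. Not. (2018), arXiv:1507.02307.

\bibitem{CMN} I. Calder\'on, M. Magee, F. Naud, \emph{Spectral gap for random Schottky surfaces}, preprint, 2024.

\bibitem{CG} Y. Canzani, J. Galkowski, \emph{Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant}, arXiv:2204.11921.

\bibitem{CABK} K. Clau\ss, E. G. Altmann, A. B\"acker, R. Ketzmerick, \emph{Structure of resonance eigenfunctions for chaotic systems with partial escape}, Phys. Rev. E \textbf{100} (2019).

\bibitem{CS} C. Croke, V. Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology \textbf{37} (1998).

\bibitem{DKS} D. Dos Santos Ferreira, C. Kenig, M. Salo, \emph{On $L^p$ resolvent estimates for Laplace--Beltrami operators on compact manifolds}, Forum Math. \textbf{26} (2014).

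\bibitem{DJN} S. Dyatlov, L. Jin, S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem{FW} F. Faure, T. Weich, \emph{Global normal form and asymptotic spectral gap for open partially expanding maps}, Comm. Math. Phys. \textbf{356} (2017).

\bibitem{Go} L. Gossart, \emph{Flat traces for a random partially expanding map}, preprint, 2019.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{HSY} B. Hunt, T. Sauer, J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem{IV} M. Ingremeau, M. Vogel, \emph{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739.

\bibitem{JN} D. Jakobson, F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012).

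\bibitem{Ji} L. Jin, \emph{Damped wave equations on compact hyperbolic surfaces}, Comm. Math. Phys. \textbf{373} (2020).

\bibitem{Le} G. Lebeau, \emph{\'Equation des ondes amorties}, in Algebraic and geometric methods in mathematical physics, Kluwer, 1996.

\bibitem{Mo} J. Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.

\bibitem{No} S. Nonnenmacher, \emph{Spectral theory of damped quantum chaotic systems}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (2011).

\bibitem{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque \textbf{187--188} (1990).

\bibitem{PPS} F. Paulin, M. Pollicott, B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque \textbf{373} (2015).

\bibitem{Sc} E. Schenck, \emph{Energy decay for the damped wave equation under a pressure condition}, Comm. Math. Phys. \textbf{300} (2010).

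\bibitem{SR} M. Sieber, K. Richter, \emph{Correlations between periodic orbits and their r\^ole in spectral statistics}, Phys. Scripta \textbf{T90} (2001).

\bibitem{Sj} J. Sj\"ostrand, \emph{Asymptotic distribution of eigenfrequencies for damped wave equations}, Publ. Res. Inst. Math. Sci. \textbf{36} (2000).

\end{thebibliography}

\end{document}
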